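\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\CA}{\mathcal A}
\newcommand{\CH}{\mathcal H}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\para}[1]{\par\bigskip\noindent{\bf (#1)}\quad}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1:}\ }
\newcommand{\eop}{\hfill$\Box$\par}

\begin{document}
\title{Obstructions of All Orders for Toric Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give explicit equations for the versal deformation of an arbitrary toric singularity, in all degrees at once. They determine the entire obstruction map $T^1\to T^2$, starting with a closed formula for the cup product.
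\end{abstract}

\tableofcontents

\section{Introduction}

\para{1.1}
The versal base space of a variety $Y$ is the zero set of a formal map
\[
\kappa=\kappa_2+\kappa_3+\dots:\ T^1_Y\longrightarrow T^2_Y ,
\]
the obstruction map. Its quadratic term $\kappa_2$ corresponds to the cup product. If $Y$ is the toric variety of a cone, then both spaces are graded by the character lattice, and one would like to read off $\kappa$ from the cone.

\para{1.2}
Altmann \cite{A1} computed $T^2_Y$ and the cup product for affine toric varieties that are smooth in codimension two. Altmann and Sletsj\o e \cite{AS} removed this hypothesis from the $T^2$-formula. Filip \cite{F1} did so for the cup product, in terms of auxiliary functions which he determined in the Gorenstein case.

Beyond the second order, equations are known for surfaces (see \cite{St}) and for isolated Gorenstein singularities \cite{A2}. The latter result was extended in \cite{AK}, \cite{ACF} and, most recently, by Filip \cite{F3}. He admits any cone, but the degrees of the parameters have to be multiples of one primitive degree. Families mixing several degrees are studied in \cite{CFP} and \cite{F2}. A description of the entire versal deformation was left open in \cite[(1.3)]{A3}, even for Gorenstein threefolds.

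In another direction, Ilten and Robins \cite{IR} found the obstructions of all orders for locally trivial deformations of $\mathbb Q$-factorial toric varieties with $H^1(\CO)=H^2(\CO)=0$. Passing to the smooth locus, they also treat all deformations of certain singular varieties. This requires smoothness in codimension two again.

\para{1.3}
We determine the versal deformation and the map $\kappa$ for every normal toric variety, affine or not, over any field. There is no restriction on the singularities, the degrees, or the order. The results are stated in \S 3 and proved in \S 4 and \S 5.

As in \cite{IR}, we trivialize a deformation over the torus and record polar parts. We do this only along the invariant divisors, where $Y$ is generically smooth. The new point is that flatness along all deeper strata, however singular they are, is equivalent to the vanishing of certain sums over lattice paths. These sums are attached to the two-dimensional cones.

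In \S 6 we apply this to three-dimensional Gorenstein singularities, isolated or not. Their versal base space turns out to be given by a single identity between automorphisms of the torus. Even in this class, the first non-vanishing term of $\kappa$ can have any order $l\ge 2$.

\section{Obstructions and base spaces (in general)}

\para{2.1}
Let $k$ be a field. By $(B,\fm)$ we denote a local Artinian $k$-algebra with residue field $k$. A {\em small extension} is a surjection $(B',\fm')\to(B,\fm)$ whose kernel $J$ satisfies $\fm'J=0$. Let $\Def_Y(B)$ be the set of isomorphism classes of deformations of $Y$ over $B$.

Since $T^1_Y$ may have infinite dimension, we treat base spaces as functors. A formal map $\Phi$ on a vector space $V$ defines
\[
B\longmapsto\{v\in V\otimes\fm\mid \Phi(v)=0\}.
\]
This makes sense because $v$ has finitely many non-zero coordinates, all nilpotent. Such a functor, together with a map to $\Def_Y$, is a {\em hull} (or miniversal base space) if the map is smooth and is bijective for $B=k[\varepsilon]/\varepsilon^2$. For $\dim V<\infty$ this is the usual notion.

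\para{2.2}
Let $Y=\Spec A$ with $A=P/I$, where $P$ is a polynomial ring and $I=(f_\mu)$. Elements of $T^2_Y$ are represented by $P$-linear maps from the module of relations among the $f_\mu$ to $A$.

Consider a deformation over $B$ and a small extension. Lift the deformed equations to $f'_\mu\in P\otimes B'$. Any relation $\rho$ extends to a relation over $B$, and we lift the latter to a tuple $\rho'$ over $B'$. The {\em obstruction class} in $T^2_Y\otimes J$ is represented by
\[
\rho\longmapsto\sum_\mu\rho'_\mu f'_\mu\in A\otimes J .
\]
It vanishes if and only if the deformation lifts to $B'$. The {\em cup product} $u\cup v$ is the obstruction to lifting $\varepsilon u+\varepsilon'v$ from $k[\varepsilon,\varepsilon']/(\varepsilon,\varepsilon')^2$ to $k[\varepsilon,\varepsilon']/(\varepsilon^2,\varepsilon'^2)$. This agrees with \cite[(2.3)]{A1}.

\section{Obstructions and base spaces (for toric varieties)}

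\para{3.1}
We use the following notation.
\begin{itemize}
\item $M$ and $N$ are dual lattices of rank $n$. For $b\in N_k=N\otimes k$, let $\partial_b$ be the derivation $x^m\mapsto\la b,m\ra x^m$ of $k[M]$.
\item $Y$ is the toric variety of a fan $\Sigma$ with primitive ray generators $a^1,a^2,\dots$. In the affine case, $\Sigma$ consists of the faces of one cone.
\item For $\tau\in\Sigma$ put $A_\tau=k[\tau^\vee\cap M]$, and fix a finite generating set $E_\tau$ of the semigroup $\tau^\vee\cap M$.
\item The indices $i$ and $ij$ stand for the cones $\la a^i\ra$ and $\la a^i,a^j\ra\in\Sigma$, with $i<j$.
\end{itemize}
For $R\in M$ let
\[
K^R_\tau=\{r\in M\mid 0\le\la a^i,r\ra<\la a^i,R\ra\ \text{ for all }a^i\in\tau\}.
\]
Let $C_\tau(-R)$ be the space of functions $\varphi:K^R_\tau\to k$ with $\varphi(r+r')=\varphi(r)+\varphi(r')$ whenever $r,r',r+r'\in K^R_\tau$. Such a function is determined by its values on the finite set $E_\tau\cap K^R_\tau$. We put
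\[
C_\tau=\bigoplus_{R\in M}C_\tau(-R),\qquad C^p=\bigoplus_{\dim\tau=p}C_\tau .
\]
Restriction, with the usual incidence signs, makes $C^\bullet$ a complex. We choose the signs so that $(du)_{ij}=u_i-u_j$ for $u\in C^1$.

Write $T^p=H^p(C^\bullet)$ for $p=1,2$. In the affine case, $C^\bullet$ is a localized form of the complex of \cite[(5.3)]{AS}, and $T^p=T^p_Y$. The particular isomorphisms we need are constructed in (4.4) and (5.2).

\para{3.2}
We have $C^0(-R)=N_k$. The space $C_i(-R)$ equals $0$, $N_k/ka^i$, or $N_k$, according to whether $\la a^i,R\ra$ is $\le0$, $=1$, or $\ge2$. Extend $b_{i1}=a^i$ to a basis $b_{i1},\dots,b_{in}$ of $N$. Then $\xi\in C^1$ has the coordinates
\[
\xi^R_{i\nu}\qquad(\la a^i,R\ra\ge2\ \text{ if }\nu=1,\quad\la a^i,R\ra\ge1\ \text{ if }\nu\ge2).
\]
With $\xi_{i\nu}=\sum_R\xi^R_{i\nu}x^{-R}$ we define, for $m,m'\in M$,
\[
U_i(m)=\prod_{\nu=1}^n(1+\xi_{i\nu})^{\la b_{i\nu},m\ra},\qquad
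\Delta_i=\det\Big(\delta_{\mu\nu}+\frac{\partial_{b_{i\mu}}\xi_{i\nu}}{1+\xi_{i\nu}}\Big)_{\mu,\nu},
\]
\[
\gamma_{ij}(m,m')=\text{the coefficient of }x^{m'-m}\text{ in }\ U_i(m)\,U_j(-m')\,\Delta_j-1 .
\]
Each two-dimensional cone of $\Sigma$ provides a wedge
\[
W_{ij}=\{m\in M\mid\la a^i,m\ra\ge0>\la a^j,m\ra\}.
\]
For $r\in K^R_{ij}$ we sum over the paths from $r$ to $r-R$ through this wedge:
\begin{equation}\label{F}
F^R_{ij}(r)=\sum_{l\ge1}(-1)^{l-1}
\sum_{\substack{m_0=r,\ m_l=r-R\\ m_1,\dots,m_{l-1}\in W_{ij}}}\
\prod_{v=1}^l\gamma_{ij}(m_{v-1},m_v).
\end{equation}
Give $\xi^R_{i\nu}$ the weight $R$. Then $\gamma_{ij}(m,m')$ has weight $m-m'$ and no constant term, so only finitely many paths contribute to a given monomial. Thus $F^R_{ij}(r)$ is a power series of weight $R$ with integer coefficients. Its linear part is the value at $r$ of the degree $-R$ part of $(d\xi)_{ij}$.

\para{3.3}
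Let $\CZ(B)$ be the set of all $\xi\in C^1\otimes\fm$ such that
\[
F^R_{ij}(r)=0\qquad\text{for all }\la a^i,a^j\ra\in\Sigma,\quad R\in M,\quad r\in E_{ij}\cap K^R_{ij}.
\]

\head{Theorem}{\em Let $Y$ be any toric variety over $k$.
\begin{itemize}
\item[(1)] For $\xi\in\CZ(B)$, the subrings
\[
\CA_i=\bigoplus_{\la a^i,m\ra\ge0}B\cdot x^mU_i(m),\qquad\CA_\tau=\bigcap_{a^i\in\tau}\CA_i
\]
of $B[M]$ are the affine charts of a flat deformation of $Y$. This identifies $\CZ(B)$ with the set of isomorphism classes of deformations over $B$ equipped with a trivialization over the torus.
\item[(2)] The tangent space of $\Def_Y$ is $T^1$. For any linear complement $S$ of $dC^0$ in $C^1$, the functor $B\mapsto\CZ(B)\cap(S\otimes\fm)$ is a hull of $\Def_Y$.
\end{itemize}}

\para{3.4}
To obtain the minimal embedding of the base space, we eliminate the linear terms by Kuranishi's method. Let $\widetilde C^2\supseteq C^2$ be the vector space with one basis element for each of the equations in (3.3). These equations form a formal map
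\[
F=d+F_2+F_3+\dots:\ C^1\longrightarrow\widetilde C^2 .
\]
Represent $T^1$ and $T^2$ by cocycles, and choose graded decompositions
\[
C^1=dC^0\oplus T^1\oplus V,\qquad\widetilde C^2=dV\oplus T^2\oplus V'.
\]
In each degree this is finite-dimensional linear algebra. Let $p:\widetilde C^2\to T^2$ be the projection. Let $h:\widetilde C^2\to V$ be the projection to $dV$, followed by $d^{-1}$.

Write $F_l(\xi)=\Phi_l(\xi,\dots,\xi)$ with graded multilinear maps $\Phi_l$, not necessarily symmetric. For $t\in T^1$ put $\xi_{(1)}=t$ and, for $l\ge2$,
\[
G_l=\sum_{v\ge2}\ \sum_{l_1+\dots+l_v=l}\Phi_v(\xi_{(l_1)},\dots,\xi_{(l_v)}),\qquad
\xi_{(l)}=-hG_l,\qquad\kappa_l(t)=pG_l .
\]
Equivalently, $\kappa_l(t)$ is a sum over the planar rooted trees with $l$ leaves, with $t$ at the leaves, the $\Phi_v$ at the vertices, $-h$ on the inner edges, and $p$ at the root.

\head{Theorem}{\em Let $\xi(t)=\sum_l\xi_{(l)}$ and $\kappa=\sum_l\kappa_l:T^1\to T^2$.
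\begin{itemize}
\item[(1)] Via $t\mapsto\xi(t)$, the zero set of $\kappa$ is a hull of $\Def_Y$.
\item[(2)] If $Y$ is affine, there is a graded isomorphism $T^2\cong T^2_Y$ with the following property. Let $B'\to B$ be a small extension, and let $t'\in T^1\otimes\fm'$ lift a zero $t$ of $\kappa$. Then $\kappa(t')$ is the obstruction class of the deformation given by $t$.
\end{itemize}}

\head{Remark}The component of $\kappa$ in $T^2(-R)$ has weight $R$. Hence it is a polynomial on the sum of any finitely many homogeneous pieces of $T^1$ whose degrees lie in an open half space. In general our equations are formal, and we make no claim about convergence.

\para{3.5}
The second order needs neither $h$ nor $p$. Let $u\in T^1(-R)$ and $v\in T^1(-S)$ be represented by vectors $u_i,v_i\in N_k$, regarded as linear functions on $M$. Put $u_{ij}=u_i-u_j$ and $v_{ij}=v_i-v_j$. Let $\chi_{ij}$ be the characteristic function of $W_{ij}$.

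\head{Theorem}{\em For any affine toric variety, the cup product $u\cup v$ is represented by the cocycle whose value at $r\in K^{R+S}_{ij}$ is
\begin{align*}
u_{ij}(r)\,v_{ij}(r)
&+u_{ij}(r)\,\big[v_j(R)-\chi_{ij}(r-R)\,v_{ij}(r-R)\big]\\
&+v_{ij}(r)\,\big[u_j(S)-\chi_{ij}(r-S)\,u_{ij}(r-S)\big].
\end{align*}}

\head{Example}Let $k=\C$ and $M=\{(\alpha,\beta)\in\Z^2\mid\alpha+\beta\in4\Z\}$, with $a^1=\alpha$ and $a^2=\beta$. Then $Y$ is the cone over the rational normal quartic. The space $T^1$ consists of
\[
(u_1,u_2)=(t_1\alpha+t_2\beta,\,0),\quad(t_3\beta,\,0),\quad(0,\,t_4\alpha)
\]
for $R=(2,2)$, $(1,3)$, $(3,1)$, respectively. For $R=(4,4)$, $(3,5)$, $(5,3)$, the set $K^R_{12}\setminus\{0\}$ consists of three equidistant points on a line. Taking the second difference identifies $T^2(-R)$ with $\C$.

The products of the first class with the three classes are
\[
-4(t_1-t_2)(t_1+t_2),\qquad-4(t_1-t_2)\,t_3,\qquad4(t_1-t_2)\,t_4 ,
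\]
and the product of the last two classes is zero. These quadrics define Pinkham's base space \cite{P}, the union of a hyperplane and a line.

\para{3.6}
In this example the $T^2$-formula of \cite{A1} gives zero. Its exact range of validity follows easily from the complex of \cite{AS}. Let $L^\bullet\subseteq C^\bullet$ consist of the restrictions of linear functions. By \cite[(6.1)]{A1}, the subspace of $T^2_Y$ described in \cite[Theorem (3.3)]{A1} is $H^2(L^\bullet)$.

\head{Proposition}{\em Let $Y$ be affine and $k=\C$. Then $H^2(L^\bullet)$ is the kernel of the localization map
\[
T^2_Y\longrightarrow\bigoplus_{\dim\tau=2}T^2_{\Spec A_\tau}.
\]
It equals $T^2_Y$ if and only if all transversal surface singularities of $Y$ have multiplicity at most three.}

\section{Proof of the base space equations}

\para{4.1}
For $\tau\in\Sigma$ consider the $A_\tau$-module
\[
H_\tau=k[M]\Big/\sum_{a^i\in\tau}A_i .
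\]
It has as a basis the $x^m$ with $\la a^i,m\ra<0$ for all $a^i\in\tau$. A map $x^r\mapsto\varphi(r)x^{r-R}$ from $A_\tau$ to $H_\tau$ involves only the values of $\varphi$ on $K^R_\tau$. It is a derivation exactly if $\varphi\in C_\tau(-R)$. Since $A_\tau$ is finitely generated, we obtain
\[
C_\tau=\Der(A_\tau,H_\tau).
\]
For a fixed $\sigma\in\Sigma$, let $\CH^p$ be the direct sum of the $H_\tau$ over its $p$-dimensional faces. These modules form the well-known Ishida complex
\begin{equation}\label{ish}
0\to A_\sigma\to\CH^0\xrightarrow{d}\CH^1\xrightarrow{d}\CH^2\xrightarrow{d}\CH^3\to\cdots,
\end{equation}
which is exact. In a degree $m\in\sigma^\vee$ this is clear. In any other degree, take the faces of a cross section of $\sigma$ that lie in the open half space $[m<0]$. Their union is contractible, and (\ref{ish}) is its augmented cochain complex; cf.\ \cite[(6.1)]{A1}.

\para{4.2}
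It is convenient to allow arbitrary tuples $g=(g_i)$ of $B$-algebra automorphisms of $B[M]$ with $g_i\equiv1$ modulo $\fm$. Put
\[
\CA_i=g_i(A_i\otimes B),\qquad\CA_\tau=\bigcap_{a^i\in\tau}\CA_i .
\]
Reduction modulo $\fm$ maps $\CA_\tau$ to $A_\tau$. An element $\xi\in C^1\otimes\fm$ defines the tuple $g_i(x^m)=x^mU_i(m)$.

Fix a two-dimensional cone $\la a^i,a^j\ra$. As vector spaces,
\[
A_i=A_{ij}\oplus k[W_{ij}],\qquad k[M]=A_j\oplus k[W_{ij}]\oplus H_{ij}.
\]
Let $\pi$ and $\pr$ be the projections onto the last two summands, extended $B$-linearly. The operator $\gamma=g_j^{-1}g_i-1$ vanishes modulo $\fm$. So we may form the Schur complement
\[
F_{ij}(g)=\pr\circ\,\gamma\circ(1+\pi\gamma)^{-1}:\ A_{ij}\otimes B\longrightarrow H_{ij}\otimes B .
\]

\head{Lemma}{\em
\begin{itemize}
\item[(1)] The following are equivalent:
(a) $\CA_{ij}\to A_{ij}$ is surjective;
(b) $F_{ij}(g)=0$;
(c) $F_{ij}(g)(x^r)=0$ for all $r\in E_{ij}$.
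\item[(2)] If $g$ comes from $\xi$, then $F_{ij}(g)(x^r)=\sum_RF^R_{ij}(r)\,x^{r-R}$, summed over the $R$ with $r\in K^R_{ij}$.
\end{itemize}}

\head{Proof}(1) The operator $1+\pi\gamma$ restricts to a bijection
\[
\{y\in A_i\otimes B\mid\pi(1+\gamma)y=0\}\longrightarrow A_{ij}\otimes B .
\]
Indeed, it sends such a $y$ to $y-\pi y$. Conversely, if $f=(1+\pi\gamma)y$ lies in $A_{ij}\otimes B$, then $y=f-\pi\gamma y$ lies in $A_i\otimes B$, and $\pi y=-\pi\gamma y$. For corresponding elements $y$ and $f$ we have $\pr y=0$, hence
\begin{equation}\label{schur}
F_{ij}(g)(f)=\pr\,(1+\gamma)y .
\end{equation}
Now $g_iy$ belongs to $\CA_j$ if and only if both $\pi$ and $\pr$ annihilate $(1+\gamma)y$. Thus $g_iy\mapsto f$ is an isomorphism $\CA_{ij}\cong\ker F_{ij}(g)$, compatible with the reduction to $A_{ij}$.

Since $\fm$ is nilpotent, (a) implies (b). Clearly (b) implies (c). Finally, (c) implies (a) because the image of $\CA_{ij}$ is a subalgebra.

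(2) We have
\[
F_{ij}(g)=\sum_{l\ge1}(-1)^{l-1}\pr\,\gamma\,(\pi\gamma)^{l-1}.
\]
So it suffices to show that $\gamma_{ij}(m,m')$ is the coefficient of $x^{m'}$ in $\gamma x^m$. Let $[\,\cdot\,]_0$ denote the constant term. We use Jacobi's residue formula
\[
[g_j(f)\,\Delta_j]_0=[f]_0\qquad(f\in B[M]).
\]
To check it, let $\omega$ be the invariant volume form of the torus, so that $g_j\omega=\Delta_j\omega$. In characteristic zero, the forms $x^m\omega$ with $m\ne0$ are exact, and hence so are their images under $g_j$. The form $g_j\omega-\omega$ is exact too, since the $d\log(1+\xi_{j\nu})$ are. Exact forms have no constant term, and the formula follows. It is an identity of power series with integer coefficients, so it holds in every characteristic.

Consequently,
\[
[x^{-m'}g_j^{-1}g_i\,x^m]_0=[g_j(x^{-m'})\,g_i(x^m)\,\Delta_j]_0=[x^{m-m'}U_i(m)\,U_j(-m')\,\Delta_j]_0 ,
\]
as required.\eop

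\para{4.3}
Next we show that cones of higher dimension impose no further conditions. Write $F(g)$ for the collection of all $F_{ij}(g)$.

\head{Lemma}{\em Assume that $F(g)=0$.
\begin{itemize}
\item[(1)] For every $\sigma\in\Sigma$, the algebra $\CA_\sigma$ is a flat deformation of $A_\sigma$.
\item[(2)] Let $g'$ lift $g$ along a small extension. Then $F(g')$ is a cocycle in $C^2\otimes J$. Adding derivations $\eta_i\in\Der(k[M])\otimes J$ to the $g'_i$ adds $d\eta$ to $F(g')$, where $\eta\in C^1\otimes J$ is the class of $(\eta_i)$.
\end{itemize}}

\head{Proof}{\em Step 1: For (1) it suffices that $\CA_\sigma\to A_\sigma$ is surjective.}
Choose lifts of the monomials of $A_\sigma$. They are part of a $B$-basis of $B[M]$. Take an element of $\CA_\sigma$ with coefficients in $\fm^v$. The $g_i$ do not change its class modulo $\fm^{v+1}$, so this class lies in $A_\sigma\otimes\fm^v/\fm^{v+1}$. By descending induction on $v$, the lifts span $\CA_\sigma$. Hence they form a basis.

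We now use induction on the length of $B$. Assuming (1) over $B$, we prove (2), and we prove (1) over $B'$ if $F(g')=0$.

{\em Step 2: A formula for $F(g')$.}
Let $\widehat\CA\subseteq B'[M]$ be the preimage of $\CA_\sigma$. It surjects onto $A_\sigma$, and we write $\hat f\mapsto f$ for this map. For $a^i\in\sigma$ define
\[
c_i:\widehat\CA\to H_i\otimes J,\qquad c_i(\hat f)=g_i'^{-1}\hat f\ \bmod A_i\otimes B' .
\]
Since $\fm'J=0$, this is a $B'$-linear derivation, with $\widehat\CA$ acting through $A_\sigma$. On $k[M]\otimes J$ it is the natural projection.

The map $F_{ij}(g')$ has values in $H_{ij}\otimes J$, so it factors through $A_{ij}$. We claim that, for the two-dimensional faces of $\sigma$,
\begin{equation}\label{key}
F_{ij}(g')(f)=c_j(\hat f)-c_i(\hat f),\qquad\text{that is,}\qquad F(g')(f)=-d\,c(\hat f).
\end{equation}
Represent $c_i(\hat f)$ and $c_j(\hat f)$ by $z_i,z_j\in k[M]\otimes J$, and put
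\[
y=g_i'^{-1}\hat f-z_i-\pi(z_j-z_i)\in A_i\otimes B'.
\]
The operator $\gamma$ of $g'$ annihilates $k[M]\otimes J$. Therefore
\[
(1+\gamma)y=(g_j'^{-1}\hat f-z_j)+(1-\pi)(z_j-z_i).
\]
The first summand lies in $A_j\otimes B'$. Hence $\pi(1+\gamma)y=0$. Since $y\equiv f$ modulo $\fm'$, equation (\ref{schur}) gives (\ref{key}).

{\em Step 3: Conclusion.}
For $\dim\sigma=2$, formula (\ref{key}) shows that $F_{ij}(g')$ is a derivation. For $\dim\sigma=3$, it shows that $dF(g')=0$. Adding the $\eta_i$ changes $\gamma$ by $\eta_i-\eta_j$, and hence $F_{ij}(g')$ by $\pr(\eta_i-\eta_j)$. This proves (2).

Suppose that $F(g')=0$. Then $dc(\hat f)=0$, so by (\ref{ish}) the element $c(\hat f)$ comes from some $z\in k[M]\otimes J$. Now $\hat f-z$ lies in every $g'_i(A_i\otimes B')$ with $a^i\in\sigma$, and it lifts $f$. By Step 1, this proves (1) over $B'$.\eop

\para{4.4}
We can now prove Theorem (3.3). We repeatedly use that a map between flat $B$-modules is injective, or bijective, if it is so modulo $\fm$.

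(1) Let $\xi\in\CZ(B)$. By the two lemmas, all $\CA_\sigma$ are flat deformations. If $A_\tau=A_\sigma[x^{-s}]$, then the localization of $\CA_\sigma$ at a lift of $x^s$ maps to $\CA_\tau$, and this map is bijective. So the charts glue. For the same reason, the construction commutes with base change.

Conversely, take a deformation with a trivialization over the torus. The rings $\CO_\sigma$ of its affine charts embed into $B[M]$. We claim that there is a unique $\xi\in C^1\otimes\fm$ with $\CO_i=\CA_i$ for all $i$.

Suppose this is known over $B$, and consider a deformation over $B'$ with rings $\CO'_i$. Choose any lift $\xi'$ of $\xi$, and form the map $c_i$ of (4.3) for the ray $\la a^i\ra$. Its restriction to $\CO'_i$ annihilates $\fm'\CO'_i$. So it is an element of $\Der(A_i,H_i)\otimes J=C_i\otimes J$. Adding $\eta\in C^1\otimes J$ to $\xi'$ subtracts $\eta_i$ from this element. Hence exactly one lift satisfies $\CO'_i\subseteq\CA'_i$ for all $i$. These inclusions are equalities by flatness, which proves the claim.

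It follows that $\CO_\sigma\subseteq\CA_\sigma$, so $\CA_\sigma\to A_\sigma$ is surjective. Lemma (4.2) gives $\xi\in\CZ(B)$, and flatness gives $\CO_\sigma=\CA_\sigma$.

(2) Composing a trivialization over $B'$ with $1+\eta$, where $\eta\in C^0\otimes J$, changes $\xi'$ by $d\eta$. Since $\CZ(k[\varepsilon]/\varepsilon^2)$ is the space of cocycles in $C^1$, the assertions about tangent spaces follow.

To prove smoothness, let $\xi\in\CZ(B)\cap(S\otimes\fm)$, and let a lift of its deformation to $B'$ be given. The torus is smooth and affine, so the trivialization lifts too. By (1) we obtain a lift $\xi'\in\CZ(B')$ of $\xi$. Its component in $dC^0$ has coefficients in $J$. A change of the trivialization removes this component.\eop

\section{Proof of the obstruction formulas}

\para{5.1}
We prove Theorem (3.4)(1). Apply Theorem (3.3)(2) with $S=T^1\oplus V$. If $\xi\in S\otimes\fm$ has the component $t$ in $T^1$, then
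\[
hF(\xi)=\xi-t+h\sum_{l\ge2}F_l(\xi).
\]
Since $\fm$ is nilpotent, the equation $hF(\xi)=0$ has exactly one solution for a given $t$. By construction, it is $\xi(t)$. Moreover, $pF(\xi(t))=\kappa(t)$.

It remains to see that $\kappa(t)=0$ implies $F(\xi(t))=0$. By induction along a small extension, we may assume this modulo $J$. Then $F(\xi(t))$ is a cocycle by Lemma (4.3), so it lies in $(dV\oplus T^2)\otimes J$. It is annihilated by $h$ and by $p$, and therefore it vanishes.\eop

\para{5.2}
We turn to Theorem (3.4)(2). Let $Y=\Spec A$ with $A=A_\sigma$, and let $T^q(A,-)$ be the cotangent functors of \cite{LS}. The summands of $\CH^0$ and $\CH^1$ are modules over smooth localizations of $A$. Hence
\[
T^q(A,\CH^0)=T^q(A,\CH^1)=0\qquad(q=1,2).
\]
Put $D^1=\CH^0/A$ and $D^2=\CH^1/D^1=\ker(\CH^2\to\CH^3)$. The connecting homomorphisms give isomorphisms
\[
\Der(A,D^2)\big/\operatorname{im}\Der(A,\CH^1)\ \xrightarrow{\ \sim\ }\ T^1(A,D^1)\ \xrightarrow{\ \sim\ }\ T^2(A,A)=T^2_Y .
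\]
Since $\Der(A,\CH^p)=C^p$, the first space is $T^2$. We identify $T^2$ with $T^2_Y$ by the negative of this composition.

\head{Lemma}{\em In the situation of Lemma (4.3)(2), the class of $F(g')$ is the obstruction class of $\CA_\sigma$.}

\head{Proof}We use the notation of (2.2) and (4.3). Lift the presentation $P\otimes B\to\CA_\sigma$ to an algebra homomorphism $e:P\otimes B'\to\widehat\CA$. By (\ref{key}), the derivation $c\circ e:P\to\CH^1\otimes J$ lifts $-F(g')$. So the first connecting map sends $-F(g')$ to the restriction of $c\circ e$ to $I$.

Now $c(e(f_\mu))=c(e(f'_\mu))$, and $e(f'_\mu)$ lies in $k[M]\otimes J$. Thus this restriction maps $f_\mu$ to the class of $e(f'_\mu)$ in $D^1\otimes J$. The second connecting map turns it into
\[
\rho\longmapsto\sum_\mu\rho_\mu\,e(f'_\mu)=e\Big(\sum_\mu\rho'_\mu f'_\mu\Big),
\]
which is the obstruction class.\eop

\medskip
For the tuple given by $\xi(t')$, the class of $F(g')$ is $\kappa(t')$. This completes the proof of Theorem (3.4).

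\para{5.3}
For Theorem (3.5) we apply the last lemma over $k[\varepsilon,\varepsilon']/(\varepsilon^2,\varepsilon'^2)$ to
\[
g'_i(x^m)=x^m\,\big(1+\varepsilon u_i(m)x^{-R}\big)\big(1+\varepsilon'v_i(m)x^{-S}\big).
\]
Since $u$ and $v$ are cocycles, $F(g')$ vanishes modulo $\varepsilon\varepsilon'$.

We have $\gamma=g_j'^{-1}(g'_i-g'_j)$. The coefficient of $\varepsilon\varepsilon'x^{m-R-S}$ in $(g'_i-g'_j)x^m$ is $u_i(m)v_i(m)-u_j(m)v_j(m)$. Applying $g_j'^{-1}$ subtracts
\[
u_{ij}(m)\,v_j(m-R)+v_{ij}(m)\,u_j(m-S)
\]
from it. Hence
\begin{align*}
\gamma x^m={}&\varepsilon\,u_{ij}(m)\,x^{m-R}+\varepsilon'\,v_{ij}(m)\,x^{m-S}\\
&+\varepsilon\varepsilon'\big[u_{ij}(m)v_{ij}(m)+u_{ij}(m)v_j(R)+v_{ij}(m)u_j(S)\big]x^{m-R-S}.
\end{align*}
Finally, $F_{ij}(g')=\pr(\gamma-\gamma\pi\gamma)$. The summand $-\gamma\pi\gamma$ contributes the two terms containing $\chi_{ij}$.\eop

\para{5.4}
It remains to prove Proposition (3.6). Since $L^p=C^p$ for $p\le1$, there is an exact sequence
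\[
0\to H^2(L^\bullet)\to T^2\to C^2/L^2 .
\]
Apply (5.2) to a two-dimensional face $\tau$. It gives $C_\tau/L_\tau=T^2_{\Spec A_\tau}$, compatibly with localization. This proves the first assertion.

A module maps to zero in a localization only if that localization vanishes. So $H^2(L^\bullet)=T^2_Y$ holds if and only if all $T^2_{\Spec A_\tau}$ are zero. Now $\Spec A_\tau$ is the product of a torus and a cyclic quotient surface singularity, say of multiplicity $\mu$. The $T^2$ of this surface is zero for $\mu\le3$, and it has dimension $(\mu-1)(\mu-3)$ otherwise; see \cite{BC}.\eop

\section{Three-dimensional Gorenstein singularities}

\para{6.1}
Let $k$ have characteristic zero. Let $\sigma$ be the cone over a lattice polygon $Q\subseteq[R^\ast=1]$ in a lattice of rank three, where $R^\ast\in M$. Number the vertices $a^1,\dots,a^w$ cyclically, and write
\[
a^{i+1}-a^i=\ell_i\,d^i\qquad(d^i\text{ primitive},\ \ell_i\ge1).
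\]
The singularity is isolated only if all $\ell_i$ equal $1$.

Call $R\in M$ {\em interior} if it is positive on $Q$. Call it {\em admissible for the $i$-th edge} if
\[
1\le\la a^i,R\ra=\la a^{i+1},R\ra\le\ell_i .
\]
We introduce a parameter $t^R_i$ for each admissible pair, with one exception. Among the degrees with $R\le1$ on $Q$, we keep only $t^{R^\ast}_2,\dots,t^{R^\ast}_w$. For values of the parameters in $\fm$, define automorphisms of $B[M]$ by
\[
\theta_i(x^m)=x^mf_i^{-\la d^i,m\ra},\qquad f_i=1+\sum_Rt^R_i\,x^{-R}.
\]
Thus $\theta_i=\exp(-\log f_i\cdot\partial_{d^i})$ belongs to the Lie algebra
\[
\fg=\bigoplus_{R\in M}\{x^{-R}\partial_b\mid\la b,R^\ast\ra=\la b,R\ra=0\},
\]
in the sense that its logarithm lies in $\fg\otimes\fm$.

We split $\fg=\fg_0\oplus\fg_1\oplus\dots\oplus\fg_w$ by degrees. The interior $R$ go to $\fg_0$. Every other $R$ goes to one $\fg_i$ with $\la a^i,R\ra\le0$. By induction on the powers of $\fm$, there are unique elements $\eta_i=\eta_i(t)\in\fg_i\otimes\fm$ such that
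\[
e^{\eta_1}\theta_1\;e^{\eta_2}\theta_2\cdots e^{\eta_w}\theta_w=e^{\eta_0}.
\]

\head{Theorem}{\em The equation $\eta_0(t)=0$ defines a hull of $\Def_Y$.}

\medskip
Factorizations of this kind are due to Kontsevich and Soibelman \cite{KS}, and they are a familiar way to construct families; see \cite{GHK}. The theorem says that here they produce all deformations, with the correct scheme structure on the base.

\head{Remark}Suppose that all $\ell_i=1$. Then each parameter with $R\ne R^\ast$ is, up to sign, the linear part of the equation of weight $R$. All other terms of that equation contain such a parameter as well, so these parameters vanish. The remaining $\theta_i$ commute. Taking logarithms gives the equations $\sum_it_i^q\,d^i=0$ $(q\ge1)$ of \cite{A2}, with $t_1=0$.

\para{6.2}
{\bf Proof:} {\em Step 1: The family.}
Describe elements of $M$ by their values $(\alpha,\beta)$ on $a^i$ and $a^{i+1}$. Exactly the pairs with $\alpha\equiv\beta\bmod\ell_i$ occur. So the semigroup of the $i$-th edge is generated by its units, by $R^\ast$, and by elements $r,r'$ with the values $(0,\ell_i)$ and $(\ell_i,0)$.

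The automorphism $\theta_i$ fixes the monomials of the units and of $R^\ast$. Moreover,
\[
x^r=\theta_i(x^rf_i),\qquad x^{r'}f_i=\theta_i(x^{r'}).
\]
Hence all generators lift to $(A_i\otimes B)\cap\theta_i(A_{i+1}\otimes B)$.

Put $g_1=1$ and $g_{i+1}=g_i\,e^{\eta_i}\theta_i$, so that $g_{w+1}=e^{\eta_0}$. Since $e^{\eta_i}$ preserves $A_i\otimes B$, each pair $(g_i,g_{i+1})$ satisfies condition (a) of Lemma (4.2). If $\eta_0=0$, then $g_{w+1}=g_1$, and Lemma (4.3) provides a deformation of $Y$.

\medskip
{\em Step 2: Annihilators.}
Suppose that $R$ has positive values $(\alpha,\beta)$ on the $i$-th edge. Let $O^R_i\subseteq N_k$ be the annihilator of $K^R_{i,i+1}$. We claim that $O^R_i$ is spanned by
\begin{itemize}
\item those of $a^i,a^{i+1}$ on which $R=1$, and
\item $d^i$, if $R$ is admissible for this edge.
\end{itemize}
For $\alpha=\beta=1$ this is clear. If $\alpha=1<\beta$, then $\beta>\ell_i$, so $r\in K^R_{i,i+1}$ and $O^R_i=ka^i$. The case $\beta=1<\alpha$ is symmetric. If $\alpha,\beta\ge2$, then $K^R_{i,i+1}$ contains $R^\ast$. It also contains $r$ or $r'$, unless $\alpha=\beta\le\ell_i$. In that last case it spans $(d^i)^\perp$. This proves the claim.

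\medskip
{\em Step 3: Tangent spaces.}
Fix $R$, and allow for the moment a parameter $t_i$ for every edge for which $R$ is admissible. Put $t_i=0$ for the other edges. The linear part of $\eta_0=0$ is $\sum_it_id^i=0$ if $R$ is interior, and it is empty otherwise.

Only the vertices with $\la a^i,R\ra>0$ contribute to $C^1(-R)$. They form a connected part of the boundary of $Q$. Along this part, the cocycle $(u_i)$ associated with $t$ satisfies
\begin{equation}\label{tan}
u_i\in(R^\ast)^\perp,\qquad u_i-u_{i+1}=t_i\,d^i .
\end{equation}
These conditions determine it up to a coboundary.

Conversely, let $(u_i)$ be any cocycle, so that $u_i-u_{i+1}\in O^R_i$. The vertices with $R\ge2$ are connected too. By Step 2, $\la u_i,R^\ast\ra$ is constant on them. Subtracting a coboundary, we make this constant zero. At the vertices with $R=1$ we achieve $\la u_i,R^\ast\ra=0$ by adding a multiple of $a^i$. Now Step 2 yields (\ref{tan}) for some $t$. So the tangent map is surjective.

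A coboundary with all $u_i\in(R^\ast)^\perp$ has the form
\[
u_i=b\ \text{ where }R\ge2,\qquad u_i=b-\la b,R^\ast\ra\,a^i\ \text{ where }R=1 .
\]
If some vertex has $R\ge2$, then $\la b,R^\ast\ra=0$, and so $t=0$. If $R\le1$ on $Q$, then the kernel is spanned by the vector with $t_i=\ell_i$ on the edges of the face $Q\cap[R=1]$. The exception made in (6.1) selects a complement of this kernel. Hence the tangent map is bijective for the parameters of (6.1).

\medskip
{\em Step 4: Smoothness.}
Let $t$ be a solution over $B$, and lift it arbitrarily to $t'$ over $B'$. Then
\[
\eta_0(t')=\sum_{R\text{ interior}}x^{-R}\partial_{b_R},\qquad b_R\in(R^\ast)^\perp\otimes J .
\]
By Step 1 and Lemma (4.3)(2), the cocycle $F(g')$ is $-\eta_0(t')$ on the edge $\la a^1,a^w\ra$ and zero on all other edges.

Suppose that the deformation lifts to $B'$. Then this cocycle is a coboundary, by Lemma (5.2). Summing around $Q$ gives $b_R\in\sum_iO^R_i\otimes J$. For an interior $R$, the vertices with $R=1$ are those of a face of $Q$, and $R$ is admissible for all edges of this face. Since $\la b_R,R^\ast\ra=0$, Step 2 implies
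\begin{equation}\label{obs}
b_R\in\operatorname{span}\{d^i\mid R\text{ is admissible for the $i$-th edge}\}\otimes J .
\end{equation}
For $R=R^\ast$ we may omit $d^1$, because $\sum_i\ell_id^i=0$.

Adding $\delta\in J$ to a parameter $t'^R_i$ with $R$ interior subtracts $\delta d^i$ from $b_R$. So we can arrange $\eta_0(t')=0$. The resulting deformation differs from the given lift by an element of $T^1\otimes J$. By Step 3, we remove this difference by adding a tangent vector to $t'$.\eop

\para{6.3}
Finally, we show that no fixed truncation of $\kappa$ decides whether a toric singularity is obstructed.

\head{Proposition}{\em For every $l\ge2$ there is a three-dimensional Gorenstein cyclic quotient singularity with $\kappa_v=0$ for all $v<l$, but $\kappa_l\ne0$.}

\head{Proof}Put $c=l(2l+1)$. Let $\sigma^\vee$ be the positive octant, with the lattice
\[
M=\{r\in\Z^3\mid(2l+1)r_1-(2l-1)r_2-2r_3\equiv0\ \bmod\ 2(4l^2-1)c\}.
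\]
Then $R^\ast=(1,1,1)$, and $Q$ is a triangle with
\[
(\ell_1,\ell_2,\ell_3)=(2,\ 2l+1,\ 2l-1).
\]
An admissible degree has two coordinates equal to some $q\le2l+1$, and its third coordinate is congruent to $q$ modulo $c$. Call the degree {\em outer} if this third coordinate is smaller than $q$. The remaining admissible degrees are interior. Since the $d^i$ are pairwise independent, $2R^\ast$ is the only interior degree contributing to $T^1$. Its contribution is spanned by $(\ell_1,\ell_2,\ell_3)$.

Take finitely many outer parameters and one more variable $s$ of weight $2R^\ast$. Let $B$ be the polynomial ring in these variables modulo all monomials of degree $l$. Put
\[
f_i=(1+s\,x^{-2R^\ast})^{\ell_i/2}+\sum_{R\text{ outer}}t^R_i\,x^{-R}.
\]
Since $s^l=0$, only admissible degrees occur.

Consider a monomial of degree less than $l$ that contains an outer parameter. Its weight has a coordinate at most $(l-1)(2l+1)-c<0$. Hence this monomial does not occur in $\eta_0$. Without the outer parameters we have $\theta_1\theta_2\theta_3=1$, because $\sum_i\ell_id^i=0$. Thus $\eta_0=0$ over $B$. So the universal first-order family on any finite-dimensional subspace of $T^1$ extends to order $l-1$. By Theorem (3.4), this means $\kappa_v=0$ for $v<l$.

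Now set the outer parameters to zero, and pass from $k[s]/s^l$ to $k[s]/s^{l+1}$. The formulas for $f_1$ and $f_2$ remain admissible. In $f_3$ we have to drop the term containing $s^l$. This gives
\[
\eta_0=\binom{l-1/2}{l}\,s^l\,x^{-2lR^\ast}\partial_{d^3}\ne0 .
\]
The degree $2lR^\ast$ is admissible only for the second edge, so (\ref{obs}) fails. Hence the deformation over $k[s]/s^l$ does not lift, and $\kappa_l\ne0$.\eop

\end{document}
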